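# Global existence and almost periodicity in time for the Benjamin–Ono equation with quasi-periodic data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the Benjamin–Ono equation $\partial_tu=\partial_x(|D|u-u^2)$ be given the initial datum $u(0,x)=U_0(\omega x)$, where $\omega\in\mathbb R^l$ and $U_0$ is a smooth real function on $\mathbb T^l$. We prove that, for every $\omega$ and every $U_0$, the solution exists for all time and remains smooth and quasi-periodic in $x$. If $\omega$ is Diophantine and $U_0$ is small in one norm of finite order, the solution is almost periodic in time, as in Deift's conjecture for the Korteweg–de Vries equation. For Baire-generic $\omega$ this fails, even for small data. The main technical step is the diagonalization of the Lax operator. Its perturbation depends on the momenta only through $\omega\cdot\xi$, so the mechanism of Graffi and Paul for the convergence of quantum normal forms is available. It gives estimates for the periodic approximations that are uniform in the period.

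**Contents.** 1. Introduction. 2. Norms and first estimates. 3. Lax operator, matrix elements, periodic flow. 4. Uniform estimates and global existence. 5. Homological equation: solution and estimate. 6. Recursive estimates. 7. Convergence of the expansion. Appendix A. Generic frequencies.

## 1. Introduction

### 1.1. Almost periodic solutions

The long-time behaviour of waves that neither decay nor repeat is a classical problem for integrable equations. Deift [De] raised it for the Korteweg–de Vries equation (KdV), conjecturing that almost periodic data give solutions that are almost periodic in time. We study it for the Benjamin–Ono equation
$$\partial_tu=\partial_x(|D|u-u^2),\qquad D=-i\partial_x. \tag{1.1}$$
For quasi-periodic functions $u(t,x)=U(t,\omega x)$ this becomes an equation on $\mathbb T^l=(\mathbb R/2\pi\mathbb Z)^l$:
$$\partial_tU=\partial_\omega(|D_\omega|U-U^2),\qquad U(0)=U_0 . \tag{1.2}$$
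Here $\partial_\omega=\omega\cdot\nabla$, $D_\omega=-i\partial_\omega$, and $|D_\omega|$ is the Fourier multiplier $|\omega\cdot k|$.

**Definition 1.1.** A global solution of (1.2) is *smoothly almost periodic* if there are $c_j\in\mathbb C$, $k_j\in\mathbb Z^l$, $\varpi_j\in\mathbb R$ such that
$$U(t,y)=\sum_j c_je^{i(k_j\cdot y+\varpi_jt)},\qquad \sum_j|c_j|(1+|k_j|+|\varpi_j|)^s<\infty\quad\text{for all }s .$$

**Remark 1.2.** In that case $t\mapsto U(t)$ is almost periodic in the sense of Bohr with values in every $C^s(\mathbb T^l)$. In particular the orbit is relatively compact and all Sobolev norms stay bounded.

**Example 1.3.** Periodic solutions of (1.1) are almost periodic in time, by a theorem of Gérard and Kappeler [GK]. The explicit multi-phase solutions [DK] are quasi-periodic in both variables, but they form finite-dimensional families.

For general quasi-periodic data with $l\ge2$, the results on (1.2) known to us are local in time [AA], [Pa]. As Aitzhan and Ambrose [AA] point out, the conservation laws contain only the derivative $\partial_\omega$. They do not control Sobolev norms on $\mathbb T^l$, so the usual route to global existence is closed.

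In this paper we prove global existence for all smooth data and all frequencies. We then prove almost periodicity for small data with Diophantine frequencies, and show that an arithmetic condition is needed.

### 1.2. Statement of the results

For $k\in\mathbb Z^l$ let $|k|=\sum|k_i|$ and $\langle k\rangle=1+|k|$. Put $\langle t\rangle=1+|t|$ and
$$\|U\|_s=\sum_k\langle k\rangle^s|\widehat U(k)| .$$
We use the following hypotheses.

- **(H1)** $U_0\in C^\infty(\mathbb T^l;\mathbb R)$.
- **(H2)** There are $\gamma,\tau>0$ with $|\omega\cdot k|\ge\gamma|k|^{-\tau}$ for all $k\ne0$.
- **(H3)** $\|U_0-\widehat U_0(0)\|_{2\tau+3}\le\varepsilon^*$, where $\varepsilon^*=\varepsilon^*(\gamma,\tau)>0$ is fixed in Section 6.

**Theorem 1.4** (Global existence). *Assume (H1), and let $\omega\in\mathbb R^l$ be arbitrary. Then (1.2) has a unique solution $U\in C^\infty(\mathbb R\times\mathbb T^l)$. For every $s$,*
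$$\|U(t)\|_s\le C_s\langle t\rangle^{N_s},$$
*where $N_s$ depends only on $s$ and $l$. For each $t$ the map $(\omega,U_0)\mapsto U(t)$ is continuous from $\mathbb R^l\times C^\infty$ to $C^\infty$.*

**Theorem 1.5** (Almost periodicity). *Assume (H1–H3). Then $U$ is smoothly almost periodic. The $\varpi_j$ are finite integer combinations of numbers $\Omega_k$, indexed by the $k$ with $\omega\cdot k>0$, which satisfy*
$$|\Omega_k-(\omega\cdot k)^2|\le2(\omega\cdot k)\|U_0\|_0 .$$
*Moreover $\sup_t\|U(t)-\widehat U_0(0)\|_0\le C(\gamma,\tau)\|U_0-\widehat U_0(0)\|_{2\tau+3}$.*

The third result shows that (H2) cannot be replaced by rational independence.

**Theorem 1.6** (Generic frequencies). *Let $l\ge2$. For a residual set of $\omega\in\mathbb R^l$ there is a residual set of $U_0\in C^\infty(\mathbb T^l;\mathbb R)$ with the following property. For every $N$ there is a time $t$ such that*
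$$\sum_{|k|>N}|\widehat U(t,k)|^2>\frac13\sum_{k\ne0}|\widehat U_0(k)|^2. \tag{1.3}$$
*The orbit of such a datum is not relatively compact in $L^2(\mathbb T^l)$. Hence it is not almost periodic, and it is unbounded in $H^s$ for every $s>0$.*

**Corollary 1.7.** *For every real $a$, equation (1.1) has a global smooth solution with datum $a(\cos x+\cos\sqrt2x)$, quasi-periodic in $x$ at all times. For $|a|$ small it is almost periodic in time.*

**Remarks.**

(i) For KdV, Damanik and Goldstein [DG] proved global existence for small *analytic* data with Diophantine frequencies. Binder, Damanik, Goldstein and Lukic [BDGL] proved almost periodicity in time for these data. Theorem 1.5 is the counterpart for (1.1), and it needs no analyticity.

(ii) Kotani [Ko] constructed a global KdV flow for smooth almost periodic data. Chapouto, Killip and Vişan [CKV] showed that a discontinuous almost periodic datum for KdV can lose its almost periodicity. The data in Theorem 1.6 are smooth and can be taken arbitrarily small.

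(iii) We do not decide whether large data with Diophantine frequencies are almost periodic in time.

### 1.3. Strategy of the paper

Graffi and Paul [GP], adapting an argument of Rüssmann [Ru], considered $-i\hbar\,\omega\cdot\nabla+\varepsilon V$ with a symbol of $V$ that depends on the momenta only through $\omega\cdot\xi$. The normal form is then an increasing function of $\omega\cdot\xi$, with slope bounded below. The divisors in the homological equation therefore stay comparable to $\omega\cdot k$. No new resonance appears, and the quadratic gain of the KAM scheme gives convergence uniformly in $\hbar$. Monotonicity plays a similar role for lattice operators; see [BLS], [KPS], [CSW].

The Lax operator of (1.2) is $D_\omega-\Pi_\omega U\Pi_\omega$, where $\Pi_\omega=\mathbf 1_{[0,\infty)}(D_\omega)$. It has the same structure, but it depends on $\omega\cdot\xi$ through a step function, so the theorem of [GP] does not apply. We show that its mechanism survives.

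In Section 2 we replace $\omega$ by rational vectors and measure distances on the resulting lattice with a word length, as in [DGL]. The lattice spacing $h$ takes over the role of $\hbar$. Section 3 gives the lower bound on the divisors, which here is the gap inequality of [GK], and recalls Gérard's explicit formula [Ge]. Section 4 derives Theorem 1.4 from that formula.

Sections 5 and 6 prove that the eigenfunctions are localized, uniformly in $h$. We cast the KAM step as a quadratic a priori inequality, in a spirit close to [AS]. In Section 7, localization turns the explicit formula into an absolutely convergent trigonometric series. Theorem 1.6 is proved in the Appendix by a category argument.

## 2. Norms and first estimates

For each integer $q\ge1$ choose a nonzero $\omega^q\in q^{-1}\mathbb Z^l$ with $|\omega-\omega^q|_\infty\le1/q$. Write
$$\omega^q=h\nu,\qquad h>0,\qquad \nu\in\mathbb Z^l\text{ primitive}.$$
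The dependence of $h$ and $\nu$ on $q$ is not displayed. Note that $h\le|\omega|_\infty+1$.

Since $k\mapsto\nu\cdot k$ maps $\mathbb Z^l$ onto $\mathbb Z$, we may define
$$[n]=\min\{|k|:\nu\cdot k=n\},\qquad\langle n\rangle_*=1+[n]\qquad(n\in\mathbb Z).$$
The length $[\,\cdot\,]$ is even and subadditive, so $\langle m+n\rangle_*\le\langle m\rangle_*\langle n\rangle_*$.

**Lemma 2.1.** *Assume (H2) and put $\sigma=\tau+1$. Then, for all $q$ and all $n\neq0$,*
$$h|n|\ge\tfrac\gamma2[n]^{-\sigma}. \tag{2.1}$$

*Proof.* Take $k$ with $\nu\cdot k=n$ and $|k|=[n]$, so that $hn=\omega^q\cdot k$. If $|k|/q\le\frac\gamma2|k|^{-\tau}$, then $|\omega^q\cdot k|\ge|\omega\cdot k|-|k|/q\ge\frac\gamma2|k|^{-\tau}$. Otherwise, since $\omega^q\cdot k$ is a nonzero multiple of $1/q$, we have $|\omega^q\cdot k|\ge1/q>\frac\gamma2|k|^{-\tau-1}$. ∎

For $y\in\mathbb T^l$ the function $u_y(x)=U_0(y+\omega^qx)$ has period $2\pi/h$. Its coefficients in the basis $e_n=e^{inhx}$ are $\widehat u_y(n)=\sum_{\nu\cdot k=n}\widehat U_0(k)e^{ik\cdot y}$. Hence
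$$\sum_n\langle n\rangle_*^s|\widehat u_y(n)|\le\|U_0\|_s . \tag{2.2}$$
All $L^p$ norms of periodic functions refer to normalized measure. The scalar product is linear in its first argument.

**Definition 2.2** (Matrix norms). For a matrix $X=(X_{mn})_{m,n\ge0}$ put
$$X^\natural(j)=\sup_{m-n=j}|X_{mn}|,\qquad |X|_s=\sum_{j\in\mathbb Z}\langle j\rangle_*^sX^\natural(j),\qquad|X|=|X|_0 .$$
For $K>0$, let $X_{\le K}$ keep the entries with $[m-n]\le K$, and let $X_{>K}=X-X_{\le K}$.

Since $(XY)^\natural\le X^\natural*Y^\natural$, we have
$$|XY|\le|X||Y|,\qquad|(XY)_{>K+K'}|\le|X_{>K}||Y|+|X||Y_{>K'}| . \tag{2.3}$$

## 3. Lax operator, matrix elements, periodic flow

### 3.1. Eigenvalues and matrix elements

Let $\Pi$ be the projection onto the Hardy space spanned by the $e_n$, $n\ge0$. Let $S$ be multiplication by $e_1$, and let $T_gf=\Pi(gf)$. For a real smooth $u$ of period $2\pi/h$, the Lax operator
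$$L=L_u=D-T_u$$
is self-adjoint on the Hardy space and has compact resolvent. Let $\lambda_0\le\lambda_1\le\cdots$ be its eigenvalues and $(f_n)$ an orthonormal eigenbasis. Put
$$a_j=\langle f_j,1\rangle,\quad w_m=\langle\Pi u,f_m\rangle,\quad b_m=\langle\Pi u,Sf_{m-1}\rangle,\quad M_{nj}=\langle S^*f_j,f_n\rangle,$$
with $b_0=0$. The next lemma comes from [GK].

**Lemma 3.1.** *We have $|\lambda_n-hn|\le\|u\|_{L^\infty}$ and*
$$\lambda_m-\lambda_n\ge h(m-n)\qquad(m\ge n). \tag{3.1}$$
*Moreover, for $m\ge1$ and $j\ne m$,*
$$|M_{m-1,j}|\le\frac{|b_m||a_j|}{h|m-j|}. \tag{3.2}$$

*Proof.* The first bound follows from the min–max principle. Comparing Fourier coefficients gives
$$LSf=S(L+h)f-\langle Sf,\Pi u\rangle1. \tag{3.3}$$
Thus $S^*LS=L+h$. In other words, the compression of $L$ to the range of $S$ has eigenvalues $\lambda_n+h$. This range has codimension one, so interlacing gives $\lambda_n+h\le\lambda_{n+1}$. This proves (3.1).

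Apply (3.3) to $f_{m-1}$ and pair with $f_j$. The result is
$$(\lambda_{m-1}+h-\lambda_j)M_{m-1,j}=b_ma_j .$$
By (3.1), the factor in parentheses has modulus at least $h|m-j|$ when $j\ne m$. ∎

### 3.2. The periodic flow

We use the following published results. They are usually stated for $h=1$. The general case follows from the scaling $u\mapsto hu(h^2t,hx)$.

**Proposition 3.2.** *Let $u$ be real, smooth and of period $2\pi/h$.*

1. [Sa], [ABFS] *Equation (1.1) has a unique global smooth periodic solution $u(t)$ with $u(0)=u$. Its mean and its $L^2$ norm are conserved.*
2. [GK], [Ge] *For every $m$, the norm $\|L_{u(t)}^m1\|_{L^2}$ does not depend on $t$.*
3. [Ge] *For $n\ge0$,*
$$\widehat u(t,n)=\langle\mathcal A^n\Pi u,1\rangle,\qquad\mathcal A=e^{ith(h+2L_u)}S^* . \tag{3.4}$$

## 4. Uniform estimates and global existence

In this section we assume only (H1). Let $u_y(t)$ be the periodic solution with datum $u_y$. The constants depend on $l$, on the order of the estimate, and on upper bounds for $|\omega|$ and for finitely many norms $\|U_0\|_s$. They do not depend on $q$, $y$ or $t$.

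### 4.1. Dependence on the base point

**Lemma 4.1.** *There are coefficients $c_k(t)$, $k\in\mathbb Z^l$, such that*
$$\widehat u_y(t,n)=\sum_{\nu\cdot k=n}c_k(t)e^{ik\cdot y},\qquad|c_k(t)|\le C_s\langle k\rangle^{-s}(1+|t||\omega^q\cdot k|)^s \tag{4.1}$$
*for every integer $s\ge0$.*

*Proof.* The self-adjoint operators $T_{u_y}$ depend smoothly on $y$ in operator norm, with uniformly bounded derivatives. Repeated use of Duhamel's formula gives, for real $\rho$ and $\alpha\ne0$,
$$\|\partial_y^\alpha e^{i\rho L_{u_y}}\|\le C|\rho|(1+|\rho|)^{|\alpha|-1}.$$
Apply Leibniz' rule to $\mathcal A^n$, where $n\ge1$ and $\|\mathcal A\|\le1$. There are at most $Cn^r$ terms in which exactly $r$ factors are differentiated. Each has norm at most $C(h|t|)^r(1+h|t|)^{|\alpha|-r}$. By (3.4),
$$|\partial_y^\alpha\widehat u_y(t,n)|\le C(1+|t|h|n|)^{|\alpha|}.$$
This also holds for $n=0$, and for $n<0$ by conjugation.

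Translation invariance and uniqueness give $\widehat u_{y+\omega^qx}(t,n)=e^{inhx}\widehat u_y(t,n)$. So the Fourier series in $y$ of this function contains only modes with $\nu\cdot k=n$. Integration by parts in $y$ yields (4.1). ∎

Estimate (4.1) trades one derivative on $\mathbb T^l$ for one derivative in $x$. It remains to control the derivatives in $x$. The conservation laws alone do not suffice, because the Sobolev inequalities for normalized measure degenerate as $h\to0$. The next lemma replaces them.

### 4.2. A bound in the supremum norm

**Lemma 4.2.** *There is a decomposition $u_y(t)=\sum_{d\ge-1}u^{(d)}$ with the following properties. The frequencies of $u^{(d)}$ lie in $[-C2^d,C2^d]$, and for $s\ge0$*
$$\|u^{(d)}\|_{L^\infty}\le B2^{d/2},\qquad\|u^{(d)}\|_{L^2}\le C2^{-ds}Z_s . \tag{4.2}$$
*Here $B=C\langle t\rangle^{l+1}\ge1$ and $Z_s=\|(1+|D|)^su_y(t)\|_{L^2}$.*

*Proof.* Let $w=\Pi u_y$ and $J=\lceil1/h\rceil$, so that $1\le Jh\le C$. We first show that, for every $f$ in the Hardy space,
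$$\Big(\sum_{j=0}^{J-1}|\langle w,\mathcal A^{*j}f\rangle|^2\Big)^{1/2}\le C\langle t\rangle\|f\|_{L^2}. \tag{4.3}$$
Let $\mathcal A_0=e^{ith(h+2D)}S^*$. The vector $\mathcal A_0^je_n$ is a unimodular multiple of $e_{n-j}$ if $j\le n$, and it vanishes otherwise. Hence $\sum_j|\langle e_n,\mathcal A_0^{*j}f\rangle|^2\le\|f\|^2$. By Minkowski's inequality and (2.2),
$$\Big(\sum_{j\ge0}|\langle w,\mathcal A_0^{*j}f\rangle|^2\Big)^{1/2}\le\|U_0\|_0\|f\|.$$
Next, $\|\mathcal A-\mathcal A_0\|\le2h|t|\|U_0\|_0$, and
$$\mathcal A^{*j}f=\mathcal A_0^{*j}f+\sum_{m<j}\mathcal A_0^{*(j-1-m)}(\mathcal A^*-\mathcal A_0^*)\mathcal A^{*m}f .$$
So the left side of (4.3) is at most $\|U_0\|_0(1+2Jh|t|\|U_0\|_0)\|f\|$. This proves (4.3).

For $d\ge0$ let $I_d$ be the set of integers in $[2^dJ,2^{d+1}J)$. Define
$$u^{(d)}(x)=2\operatorname{Re}\frac1J\sum_{j=0}^{J-1}\sum_{m\in I_d}\widehat u_y(t,j+m)e^{i(j+m)hx}.$$
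This applies to $u_y(t)$ a multiplier with values in $[0,1]$, supported in $2^dJ\le|n|<(2^{d+1}+1)J$. The sum of these multipliers is at most $1$, and equals $1$ for $|n|\ge2J$. Let $u^{(-1)}=u_y(t)-\sum_{d\ge0}u^{(d)}$. The claims on frequencies and on $L^2$ norms follow.

The operator $\mathcal A^*$ is an isometry and $\mathcal A1=0$. So the vectors $\mathcal A^{*m}1$ are orthonormal, and $f=\sum_{m\in I_d}e^{-imhx}\mathcal A^{*m}1$ has norm $(2^dJ)^{1/2}$. By (3.4), the Cauchy–Schwarz inequality and (4.3),
$$|u^{(d)}(x)|\le\frac2J\sum_{j<J}|\langle w,\mathcal A^{*j}f\rangle|\le C\langle t\rangle2^{d/2}.$$
Finally, (4.1) with $s=l+1$ gives $|u^{(-1)}|\le\sum_{|\omega^q\cdot k|\le2Jh}|c_k(t)|\le C\langle t\rangle^{l+1}$. ∎

**Lemma 4.3.** *For every integer $m\ge1$ we have $Z_m\le C_mB^{4m^2}$.*

*Proof.* Write $u$ for $u_y(t)$. We have $L_u1=-\Pi u$ and $[D,T_g]=T_{Dg}$. Hence $L_u^{m+1}1+D^m\Pi u$ is a fixed linear combination of terms
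$$T_{D^{i_1}u}\cdots T_{D^{i_{r-1}}u}\Pi D^{i_r}u,\qquad2\le r\le m+1,\quad i_1+\dots+i_r=m+1-r. \tag{4.4}$$
For such a term put
$$\rho_a=\frac{i_a+1/2}{m+1-r/2},\qquad p_a=2/\rho_a\qquad(a=1,\dots,r).$$
Then $\sum\rho_a=1$, $\;2<p_a<\infty$, and $\rho_a\ge(i_a+\frac12)/m$.

By Hölder's inequality and M. Riesz' theorem, the $L^2$ norm of (4.4) is at most $C\prod_a\|D^{i_a}u\|_{L^{p_a}}$. The constant does not depend on $h$, by scaling. Bernstein's inequality and interpolation in (4.2) give
$$\|D^{i_a}u^{(d)}\|_{L^{p_a}}\le C\,2^{d\,[\,i_a+\frac12-\rho_a(m+\frac14)\,]}B^{1-\rho_a}Z_{m-1/4}^{\rho_a}.$$
The quantity in square brackets is negative, so we can sum over $d$. Thus (4.4) has norm at most $CB^mZ_{m-1/4}$.

By Proposition 3.2, $Z_0$ and $\|L_u^{m+1}1\|_{L^2}$ keep their initial values. These are bounded uniformly, by (2.2) and $h|n|\le C[n]$. Since $u$ is real, $Z_m\le C(Z_0+\|D^m\Pi u\|_{L^2})$. Interpolating between $Z_0$ and $Z_m$, we get
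$$Z_m\le C+CB^mZ_m^{1-1/(4m)}.$$
As $Z_m$ is finite, the lemma follows. ∎

### 4.3. Proof of Theorem 1.4

Lemma 4.3 gives $|c_k(t)|\le CB^{4m^2}(1+|\omega^q\cdot k|)^{-m}$. Multiplying by (4.1) with $s=m$, we obtain
$$|c_k(t)|^2\le C\langle t\rangle^mB^{4m^2}\langle k\rangle^{-m}.$$
Hence $U^q(t,y)=\sum_kc_k(t)e^{ik\cdot y}$ satisfies $\|U^q(t)\|_s\le C_s\langle t\rangle^{N_s}$ for all $s$, uniformly in $q$. By construction,
$$U^q(t,y+\omega^qx)=u_y(t,x). \tag{4.5}$$
So $U^q$ solves (1.2) with frequency $\omega^q$, and the equation bounds $\partial_tU^q$ as well. By the Arzelà–Ascoli theorem, a subsequence converges in every norm $\|\cdot\|_s$, locally uniformly in $t$. The limit solves (1.2) with frequency $\omega$ and obeys the same bounds. It is smooth in $t$ by the equation.

If $U$ and $U'$ are two smooth solutions, then
$$\frac d{dt}\int(U-U')^2=-\int\partial_\omega(U+U')\,(U-U')^2 .$$
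Gronwall's lemma gives uniqueness. In particular the whole sequence $U^q$ converges to $U$.

The bounds are uniform on bounded sets of $(\omega,U_0)$. The same argument of compactness and uniqueness therefore gives continuity in $(\omega,U_0)$. ∎

## 5. Homological equation: solution and estimate

From now on we assume (H1) and (H2), and we let $u(x)=U_0(\omega^qx)$. For $\kappa\in[0,1]$ consider $L_{\kappa u}=D-V$, where $V=\kappa T_u$. Let
$$F_{mn}=\langle f_n,e_m\rangle,\qquad\Lambda=\operatorname{diag}(\lambda_n)$$
be its matrices of eigenvectors and eigenvalues. Then $F$ is unitary and $(D-V)F=F\Lambda$. Put
$$\theta(K)=|F_{>K}|,\qquad v(K)=|V_{>K}|,\qquad\mu_s=\sup_{i\ge0}2^{si}\theta(2^{i-1}).$$
Since $[j]\geq1$ for $j\neq0$, both $\theta$ and $v$ are constant on $(0,1)$. By (2.2), $|V|\le\|U_0\|_0$ and $v(K)\le K^{-s}\|U_0\|_s$.

We first record a qualitative fact, for which no uniformity in $q$ is claimed.

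**Lemma 5.1.** *For fixed $q$ and $s$, the quantity $\mu_s$ is finite and continuous in $\kappa$. It vanishes at $\kappa=0$.*

*Proof.* Let $Q=D-hn$. Then $Qf_n=(\lambda_n-hn)f_n+\kappa T_uf_n$ and $[Q,T_g]=T_{Dg}$. By induction, $\|Q^Nf_n\|\le C_N$ uniformly in $n$ and $\kappa$. So $F^\natural(j)\le C_N(h|j|)^{-N}$ for $j\ne0$. Since $[j]\le[1]\,|j|$, each series $|F|_s$ converges uniformly in $\kappa$.

By (3.1), the eigenvalues are separated by at least $h$. The Riesz formula on circles of radius $h/2$ shows that the eigenprojections $P_n$ are Lipschitz in $\kappa$, uniformly in $n$. As $|F_{mn}|^2=\langle P_ne_m,e_m\rangle$, each $F^\natural(j)$ is continuous in $\kappa$. This gives the continuity of $\mu_s$. At $\kappa=0$ the matrix $F$ is diagonal. ∎

The next proposition is the KAM step. Its constant does not depend on $q$.

**Proposition 5.2.** *Suppose that $|V|\le1$ and $\theta(1/2)\le1$. Then, for $K\ge1/8$,*
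$$\theta(4K)-\theta(8K)\le C(\gamma,\tau)K^\sigma\big(\theta(K/2)^2+v(K/2)\big). \tag{5.1}$$

*Proof.* Write $\theta=\theta(K/2)$ and $v=v(K/2)$. The diagonal entries of $F$ have modulus at most one, so $|F|\le2$. Let
$$G=(F^*)_{\le K},\qquad G'=F^*-G .$$
Then $|G|\le2$ and $|G'|=\theta(K)\le\theta$. We regard $G$ as an approximate diagonalization.

*The error.* Put $R=\Lambda G-G(D-V)$. We have $\Lambda F^*-F^*D=-F^*V$. The map $X\mapsto\Lambda X-XD$ acts entry by entry, so it commutes with truncation. Hence
$$R=GV-(F^*V)_{\le K}=(F^*V)_{>K}-G'V .$$
Apply (2.3) to the second expression to bound $R$, and to the first to bound $R_{>2K}$. This gives
$$|R|\le2\theta+2v,\qquad|R_{>2K}|\le2v .$$
Using (2.3) once more, and $\theta\le1$,
$$|(RF)_{>3K}|\le|R_{>2K}||F|+|R|\,\theta(K)\le2\theta^2+6v. \tag{5.2}$$

*The homological equation.* The matrix $Y=GF$ satisfies
$$\Lambda Y-Y\Lambda=RF,\qquad\text{that is,}\qquad(\lambda_m-\lambda_n)Y_{mn}=(RF)_{mn}.$$
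By (3.1) and (2.1), the divisors satisfy
$$|\lambda_m-\lambda_n|\ge h|m-n|\ge\tfrac\gamma2[m-n]^{-\sigma}\qquad(m\neq n).$$
Thus they are never smaller than those of the unperturbed operator. With (5.2) we obtain
$$\sum_{3K<[j]\le9K}Y^\natural(j)\le\frac2\gamma(9K)^\sigma(2\theta^2+6v). \tag{5.3}$$

*Recovering $F$.* Let $E=G^*G-I$. Since $FF^*=I$, we have $E=-G'^*G-FG'$, so $|E|\le4\theta$. Also $E_{>2K}=0$. Now
$$F=G^*Y-EF .$$
Consider the entries with $4K<[m-n]\le8K$. In $G^*Y$ they involve only the diagonals of $Y$ that appear in (5.3). In $EF$ they involve only $F_{>2K}$. Hence
$$\theta(4K)-\theta(8K)\le\frac4\gamma(9K)^\sigma(2\theta^2+6v)+4\theta^2 ,$$
which gives (5.1). ∎

## 6. Recursive estimates

**Proposition 6.1.** *There is $\varepsilon_0(\gamma,\tau)>0$ with the following property. If $\|U_0\|_{2\sigma+1}\le\varepsilon_0$, then at $\kappa=1$*
$$|F|_\sigma\le2,\qquad|F|_s\le C_s\quad\text{for all }s .$$
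*The constants $C_s$ depend on $\gamma$, $\tau$, $U_0$, but not on $q$.*

*Proof.* Let $\varepsilon_0\le1$, so that $|V|\le1$. Suppose that, for some $\kappa$, we have $\theta(1/2)\le1$. Take $K=2^{i-3}$ in (5.1), with $i\ge0$. For $s\ge1$,
$$\theta(2^{i-4})^2\le C_s2^{-(s+\sigma)i}\mu_{(s+\sigma)/2}^2,\qquad v(2^{i-4})\le C_s2^{-(s+\sigma)i}\|U_0\|_{s+\sigma}.$$
Therefore
$$\theta(2^{i-1})-\theta(2^i)\le C_s2^{-si}\big(\mu_{(s+\sigma)/2}^2+\|U_0\|_{s+\sigma}\big).$$
Since $\theta(K)\to0$ as $K\to\infty$, summation over $i$ gives
$$\mu_s\le C_s\big(\mu_{(s+\sigma)/2}^2+\|U_0\|_{s+\sigma}\big). \tag{6.1}$$
Here $C_s$ depends only on $s$, $\gamma$ and $\tau$.

Take $s=\sigma+1$ and write $\mu=\mu_{\sigma+1}$. Since $\mu_s$ increases with $s$, there is $\bar C=\bar C(\gamma,\tau)\ge1$ such that $\mu\le\bar C(\mu^2+\varepsilon_0)$ whenever $\mu\le1$. Choose $\varepsilon_0<1/(4\bar C^2)$. Then
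$$\mu\le\frac1{2\bar C}\quad\Longrightarrow\quad\mu\le2\bar C\varepsilon_0<\frac1{2\bar C}.$$
By Lemma 5.1, the set of $\kappa$ for which $\mu\le1/(2\bar C)$ is open and closed in $[0,1]$ and contains $0$. So $\mu\le2\bar C\varepsilon_0$ at $\kappa=1$.

Now apply (6.1) successively with $s=\sigma+2^j$, $j=1,2,\dots$. For this value, $(s+\sigma)/2=\sigma+2^{j-1}$. Hence every $\mu_s$ is bounded independently of $q$.

Finally, summation over dyadic shells gives $|F|_s\le1+2^{s+1}\mu_{s+1}$. Decreasing $\varepsilon_0$ makes $|F|_\sigma\le2$. ∎

We apply this to the coefficients of Section 3.1. Put
$$\alpha_j=\langle j\rangle_*^\sigma|a_j|,\qquad\beta_m=|w_m|+\tfrac2\gamma\langle m\rangle_*^\sigma|b_m|,$$
$$A_s=\sum_{j\ge0}\langle j\rangle_*^s\alpha_j,\qquad B_s=\sum_{m\ge0}\langle m\rangle_*^s\beta_m .$$

**Corollary 6.2.** *There is $\varepsilon^*(\gamma,\tau)>0$ such that, if $\|U_0\|_{2\tau+3}\le\varepsilon^*$, then all $A_s$ and $B_s$ are bounded uniformly in $q$, and*
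$$A_0B_0\le C(\gamma,\tau)\|U_0\|_{2\tau+3}\le\tfrac12 .$$

*Proof.* We have
$$a_j=F_{0j},\qquad w_m=\sum_{n\ge0}\widehat u(n)\overline{F_{nm}},\qquad b_m=\sum_{n\ge1}\widehat u(n)\overline{F_{n-1,m-1}} .$$
So $|w_m|$ and $|b_m|$ are at most $\sum_n|\widehat u(n)|F^\natural(n-m)$. By (2.2),
$$A_s\le|F|_{s+\sigma},\qquad B_s\le(1+2/\gamma)\|U_0\|_{s+\sigma}|F|_{s+\sigma}.$$
Since $2\sigma+1=2\tau+3$, Proposition 6.1 concludes the proof. ∎

## 7. Convergence of the expansion

**Proof of Theorem 1.5.** If $U$ solves (1.2), so does $c+U(t,y-2ct\omega)$. This transformation replaces $\Omega_k$ by $\Omega_k-2c\,\omega\cdot k$ in the expansion obtained below. So we may assume $\widehat U_0(0)=0$, and Corollary 6.2 applies.

*The periodic expansion.* Write (3.4) in the basis $(f_j)$:
$$\widehat u(t,n)=\sum_{z_0,\dots,z_n\ge0}w_{z_0}\Big(\prod_{i=1}^ne^{ith(h+2\lambda_{z_i})}M_{z_iz_{i-1}}\Big)a_{z_n}. \tag{7.1}$$
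The bound (7.4) below shows that this sum converges absolutely.

We view $(z_0,\dots,z_n)$ as a path. A step is *regular* if $z_i=z_{i-1}-1$, and is a *jump* otherwise. A path with $r$ jumps is determined by the list
$$\pi=(m_0,j_0,\dots,m_r,j_r).$$
Here $m_0$ is the initial point and $j_r$ is the final point. The $i$-th jump goes from $j_{i-1}$ to $m_i-1$, so $m_i\ne j_{i-1}$.

The steps before the first jump land at $m_0-1,\dots,j_0$. The $i$-th jump and the regular steps after it land at $m_i-1,\dots,j_i$. So the number of steps and the total frequency of the path are
$$n(\pi)=\sum_{i=0}^r(m_i-j_i),\qquad\varpi(\pi)=\sum_{i=0}^r(\Omega_{m_i}-\Omega_{j_i}),\qquad\text{where }\ \Omega_m=\sum_{j<m}h(h+2\lambda_j).$$
The $\Omega_m$ are the frequencies found in [GK]. By Lemma 3.1,
$$|\Omega_m-(hm)^2|\le2hm\|U_0\|_0. \tag{7.2}$$
Summing (7.1) over $n$, we get
$$\Pi u(t,x)=\sum_\pi C_\pi\,e^{i(n(\pi)hx+\varpi(\pi)t)}, \tag{7.3}$$
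with coefficients $C_\pi$ independent of $t$ and $x$.

A regular step contributes a factor of modulus at most one. By (3.2) and (2.1), the $i$-th jump contributes at most $\beta_{m_i}\alpha_{j_{i-1}}$. The two ends contribute at most $\beta_{m_0}\alpha_{j_r}$. Thus
$$|C_\pi|\le\prod_{i=0}^r\beta_{m_i}\alpha_{j_i}.$$
Define the size of a path by $|\pi|=\sum_i(\langle m_i\rangle_*+\langle j_i\rangle_*)$. For $s\ge1$ we have $|\pi|^s\le(2r+2)^{s-1}\sum_i(\langle m_i\rangle_*^s+\langle j_i\rangle_*^s)$. Corollary 6.2 then gives, uniformly in $q$,
$$\sum_\pi|C_\pi|\le2A_0B_0,\qquad\sum_\pi|C_\pi||\pi|^s\le(A_sB_0+A_0B_s)\sum_{r\ge0}(2r+2)^s2^{-r}\le C_s. \tag{7.4}$$

*The limit $q\to\infty$.* For each $m\ge0$ choose $k^q(m)\in\mathbb Z^l$ with $\nu\cdot k^q(m)=m$ and $|k^q(m)|=[m]$. Applied to each entry of $\pi$, this embeds the set of paths into the fixed countable set
$$\mathcal P=\bigcup_{r\ge0}(\mathbb Z^l)^{2r+2}.$$
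For $\mathbf k=(k_0,k_0',\dots,k_r,k_r')\in\mathcal P$ put
$$|\mathbf k|=\sum_i(\langle k_i\rangle+\langle k_i'\rangle),\qquad K(\mathbf k)=\sum_i(k_i-k_i').$$
The embedding preserves size, and $\mathcal P$ has finitely many elements of each size.

Let $C^q_{\mathbf k}=C_\pi$ if $\mathbf k$ is the image of $\pi$, and $C_{\mathbf k}^q=0$ otherwise. Let $\Omega^q_k=\Omega_{\nu\cdot k}$ if $\nu\cdot k\ge0$, and $\Omega_k^q=0$ otherwise. By (4.5) and (7.3),
$$U^q(t,\omega^qx)=-\widehat u(0)+2\operatorname{Re}\sum_{\mathbf k\in\mathcal P}C^q_{\mathbf k}\exp\Big(ix\,\omega^q\cdot K(\mathbf k)+it\sum_i(\Omega^q_{k_i}-\Omega^q_{k_i'})\Big).$$

By (7.2) and (7.4), there is a subsequence along which $\Omega_k^q\to\Omega_k$ and $C^q_{\mathbf k}\to C_{\mathbf k}$ for all $k$ and $\mathbf k$. The limits satisfy (7.4). They also satisfy (7.2), with $hm$ replaced by $\omega\cdot k$, when $\omega\cdot k\ge0$. Only vectors $k$ with $\omega\cdot k\ge0$ occur in an index $\mathbf k$ with $C_{\mathbf k}\ne0$.

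By (7.4) the tails of the series are uniformly small, so we may pass to the limit term by term. The left side tends to $U(t,\omega x)$, by Section 4.3. Also $\widehat u(0)=\sum_{\nu\cdot k=0}\widehat U_0(k)\to0$, because $\omega\cdot k\ne0$ for $k\neq0$. The line $x\mapsto\omega x$ is dense in $\mathbb T^l$, so
$$U(t,y)=2\operatorname{Re}\sum_{\mathbf k\in\mathcal P}C_{\mathbf k}\exp\Big(iK(\mathbf k)\cdot y+it\sum_i(\Omega_{k_i}-\Omega_{k_i'})\Big).$$

Here $|K(\mathbf k)|\le|\mathbf k|$, and the time frequency is $O(|\mathbf k|^2)$. So the second bound in (7.4) gives the summability required in Definition 1.1. The first bound and Corollary 6.2 give the estimate for $\sup_t\|U(t)\|_0$. ∎

Corollary 1.7 follows from Theorems 1.4 and 1.5, since $(1,\sqrt2)$ satisfies (H2).

## Appendix A. Generic frequencies

**Proof of Theorem 1.6.** Let $\mathcal G_N$ be the set of pairs $(\omega,U_0)$ for which (1.3) holds at some time. It is open, by Theorem 1.4. We show that it is dense. Then $\bigcap_N\mathcal G_N$ is residual in $\mathbb R^l\times C^\infty$, and the Kuratowski–Ulam theorem gives the result.

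It suffices to approximate a pair in which $\omega$ has rationally independent components and
$$\mathcal V=\sum_{k\ne0}|\widehat U_0(k)|^2>0 .$$
Let $Q$ be the projection onto the modes with $\nu\cdot k\ne0$. Let $P$ be the projection onto the modes with $|k|\le N$. Norms below are those of $L^2(\mathbb T^l)$. Take $q$ so large that $\|QU_0\|^2>\frac34\mathcal V$, and let $U$ be the solution with frequency $\omega^q$.

On each closed orbit of $\omega^q$ the mean and the $L^2$ norm are conserved. Hence $\|QU(t)\|=\|QU_0\|$. If $(\omega^q,U_0)\in\mathcal G_N$ we are done. So suppose that
$$\|(1-P)U(t)\|^2\le\mathcal V/3\qquad\text{for all }t .$$

Since $l\ge2$, there is $k_0\ne0$ with $\nu\cdot k_0=0$. Let $g(y)=\delta\cos(k_0\cdot y)$, with $\delta>0$ small. This function is constant on the orbits of $\omega^q$. By Galilean invariance on each orbit, the solution with datum $U_0+g$ is
$$\widetilde U(t)=g+\mathcal T_tU(t),\qquad(\mathcal T_tf)(y)=f\big(y-2tg(y)\omega^q\big).$$
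On the span of the modes with $\nu\cdot k=n$, the operator $\mathcal T_t$ is multiplication by $e^{-2itnhg}$, and it preserves that span. So $\mathcal T_t$ is unitary and commutes with $Q$.

Each matrix element of $P\mathcal T_tPQ$ is either zero or, up to a phase, a Bessel function evaluated at $2tnh\delta$ with $n\ne0$. As $P$ has finite rank, $\|P\mathcal T_tPQ\|\to0$ when $t\to\infty$. Therefore
$$\|PQ\widetilde U(t)\|\le\|(1-P)U(t)\|+o(1)\le(\mathcal V/3)^{1/2}+o(1).$$
Since $\|Q\widetilde U(t)\|^2=\|QU_0\|^2>\frac34\mathcal V$, for large $t$ we get
$$\|(1-P)\widetilde U(t)\|^2>\Big(\frac34-\frac13\Big)\mathcal V=\frac5{12}\mathcal V .$$
For small $\delta$ this exceeds the right side of (1.3) for the datum $U_0+g$. Hence $(\omega^q,U_0+g)\in\mathcal G_N$. ∎
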